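\documentclass[11pt, oneside]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\DeclareMathOperator{\R}{R}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\newcommand*{\Z}{\mathbf{Z}}
\newcommand*{\F}{\mathbf{F}}
\newcommand*{\A}{\mathbf{A}}
\renewcommand*{\P}{\mathbf{P}}
\newcommand*{\calO}{\mathcal{O}}
\newcommand*{\calL}{\mathcal{L}}
\newcommand*{\calM}{\mathcal{M}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{\textbf{RATIONAL POINTS AND THE DESCENT OF UNIRATIONALITY}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
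\maketitle

\begin{abstract}
Koll\'ar asked whether a smooth projective geometrically unirational variety with a rational point must have dense rational points, and whether density forces it to be unirational. We show that both answers are negative, already for surfaces, in every positive characteristic. Over every field of characteristic $p$ that is not separably closed, we construct a smooth projective geometrically unirational variety which has a rational point but no rational curve. As an application, we show that maximal rationally connected fibrations need not exist in characteristic $p$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A projective variety that is unirational over its ground field has a rational point. For cubic hypersurfaces there is a converse, which goes back to Segre and was proved over all fields by Koll\'ar.

\begin{theorem}[{\cite[Th.\,1.1]{kollarcubic}}]
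\label{cubic}
A smooth cubic hypersurface of dimension at least $2$ over a field $K$ is unirational over $K$ if and only if it has a $K$-point.
\end{theorem}

Now let $X$ be any smooth projective variety over an infinite field $K$, and suppose that $X$ is unirational over $\overline{K}$. One has the implications
\begin{equation}
\label{implications}
X \text{ is unirational over } K \quad\Longrightarrow\quad X(K) \text{ is dense in } X \quad\Longrightarrow\quad X(K) \neq \emptyset .
\end{equation}
Koll\'ar asked whether they can be reversed \cite[Question 1.3]{kollarcubic}. He expected that they cannot, but no counterexample was known. The closest results concern varieties over imperfect fields that are regular but not smooth. Koll\'ar gave a cubic of this kind in characteristic $3$ with only three rational points. Oguiso and Schr\"oer \cite{oguisoschroeer} then showed, using hypersurfaces of degree $p \geq 3$, that neither implication can be reversed for regular varieties. These examples rely on the failure of smoothness, and they become unirational only after an inseparable extension.

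In this paper we answer the question as it was posed, for smooth projective varieties. Our main result is the following.

\begin{theorem}
\label{main}
Let $K$ be a field of characteristic $p > 0$ that is not separably closed. There is a smooth projective $K$-variety $X$ of positive dimension such that
\begin{itemize}
\item[(i)] $X(K) \neq \emptyset$;
\item[(ii)] $X$ is unirational over a finite separable extension of $K$;
\item[(iii)] every $K$-morphism $\P^1_K \rightarrow X$ is constant, and $X$ is not unirational over $K$.
\end{itemize}
If $K$ has a separable quadratic extension, then $X$ may be taken to be a surface.
\end{theorem}

Thus, among perfect fields of characteristic $p$, the analogue of Theorem \ref{cubic} for all smooth projective geometrically unirational varieties holds only over the algebraically closed ones. The two implications in (\ref{implications}) can also be treated separately.

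\begin{theorem}
\label{both}
Let $p$ be a prime.
\begin{itemize}
\item[(i)] Over every global field $K$ of characteristic $p$ there is a smooth projective geometrically unirational surface $X$ such that $X(K)$ is finite and nonempty.
\item[(ii)] Over every local field $K$ of characteristic $p$ there is a smooth projective geometrically unirational surface $X$ such that $X(K)$ is dense, but $X$ is not unirational over $K$.
\end{itemize}
\end{theorem}

Dimension two is the least possible, since a smooth projective geometrically unirational curve with a rational point is $\P^1$.

The examples are defined by a single equation. Fix a power $q > 1$ of $p$. Let $L$ be a Galois $K$-algebra whose group is cyclic of order $m \geq 2$, with generator $\tau$. Inside the Weil restriction of the projective plane, set
\begin{equation}
\label{XLeqn}
X_L := \left\{ x_0^q\,\tau(x_0) + x_1^q\,\tau(x_1) + x_2^q\,\tau(x_2) = 0 \right\} \subset \R_{L/K}(\P^2_L).
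\end{equation}
We can say exactly when this variety is unirational.

\begin{theorem}
\label{criterion}
The scheme $X_L$ is a smooth projective $K$-variety of dimension $m$, and it has a $K$-point. If $L$ is not a field, then $X_L$ is unirational over $K$. If $L$ is a field, then $X_L(K(s_1, \dots, s_n)) = X_L(K)$ for all $n \geq 1$, where the $s_i$ are indeterminates.
\end{theorem}

Since the construction commutes with field extension, this gives a complete picture over finite fields.

\begin{corollary}
\label{finitefields}
For every prime $p$ and every $m \geq 2$, there is a smooth projective $\F_p$-variety of dimension $m$, with an $\F_p$-point, which is unirational over $\F_{p^n}$ if and only if $\gcd(m, n) > 1$. When $\gcd(m,n) = 1$, it admits no nonconstant $\F_{p^n}$-morphism from $\P^1$.
\end{corollary}

\begin{proof}
Take $L = \F_{p^m}$ in Theorem \ref{criterion}. The algebra $\F_{p^m} \otimes_{\F_p} \F_{p^n}$ is a field precisely when $\gcd(m,n) = 1$.
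\end{proof}

For $m = 6$ we get a variety that is unirational over extensions of degrees $2$ and $3$, but not over the ground field. For $p = q = m = 2$ we get a K3 surface over $\F_2$ that is unirational over $\F_4$ and has no rational curve over $\F_2$.

Theorem \ref{criterion} also has a geometric consequence. In characteristic $0$, a chain of rational curves through general points of a smooth projective variety can be replaced by a single rational curve. This is why the maximal rationally chain connected fibration of Campana and Koll\'ar--Miyaoka--Mori has rationally connected fibers (\cite{campana}, \cite{kmm}, \cite[IV.3.10, IV.5]{kollarbook}). We show that in characteristic $p$ such chains may be impossible to shorten at all.

To state this, we need a definition. Let $U$ be an open subset of a variety $Z$ over an algebraically closed field. A {\em $U$-chain of length $n$} from $z_0$ to $z_n$ consists of closed points $z_0, \dots, z_n \in U$ and morphisms $f_i \colon \P^1 \rightarrow Z$, $1 \leq i \leq n$, with $f_i(0) = z_{i-1}$ and $f_i(\infty) = z_i$.

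\begin{theorem}
\label{chains}
Let $k$ be an algebraically closed field of characteristic $p > 0$, and let $r \geq 2$. There are a smooth projective $k$-variety $Z$ and a dense open $U_0 \subset Z$ with the following property. For every dense open $U \subset U_0$, a general pair of points of $Z$ is joined by a $U$-chain of length $r$, but by no shorter $U$-chain.
\end{theorem}

\begin{corollary}
\label{nomrc}
Over every uncountable algebraically closed field of characteristic $p > 0$, there is a smooth projective variety $Z$ with no maximal rationally connected fibration. That is, no dominant rational map $\mu\colon Z \dashrightarrow Q$ with rationally connected general fibers contracts all rational curves through a very general point of $Z$.
\end{corollary}

\begin{proof}
Take $r = 2$ in Theorem \ref{chains}. Given $\mu$, choose $U \subset U_0$ on which $\mu$ is defined. Two very general points are joined by a $U$-chain of length $2$. Each of its curves passes through one of the two points, so both are contracted. Hence $Q$ is a point and $Z$ is rationally connected. But a general pair of points is not joined by a $U$-chain of length $1$.
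\end{proof}

Let us explain the idea behind Theorem \ref{criterion}. Over a separable closure, $X_L$ is a subvariety of $(\P^2)^m$, so a rational curve on it has $m$ degrees. A Wronskian computation shows that two consecutive degrees must be unequal. On the other hand, when $L$ is a field, the Galois group permutes the factors transitively, so a curve defined over $K$ has all of its degrees equal.

For $m = 2$, the untwisted surface is well known. When $q = 2$ it is Mukai's model of the supersingular K3 surface studied by Dolgachev and Kond\=o \cite{dolgachevkondo}. For general $q$ it is one of Shimada's Frobenius incidence varieties, and its smoothness and unirationality are proved in \cite{shimada}. Bounding curves by twisted differential forms is an idea of Bogomolov \cite{bogomolov}, and descent along Frobenius goes back at least to Samuel \cite{samuel}. Church \cite{church} recently combined the two to obstruct unirationality over $\overline{\F}_p$. What we add is that this obstruction can appear after a Galois twist of a variety which is itself unirational.

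Our examples have nonzero regular forms of top degree, so their parametrizations are inseparable. We therefore say nothing about Koll\'ar's question in characteristic $0$, or for separably unirational varieties. We also do not treat imperfect separably closed fields. Inseparability is essential in Theorem \ref{main}(iii): over a local field, every rational point of a smooth projective separably rationally connected variety lies on a rational curve \cite{kollarlocal}.

The plan of the paper is as follows. In \S\ref{defsection} we construct the varieties and their twists, and in \S\ref{paramsection} we parametrize the twists by algebras that are not fields. The main technical result, on points over function fields, is proved in \S\ref{pointssection}. We deduce Theorems \ref{main}--\ref{criterion} in \S\ref{unirsection}, and Theorem \ref{chains} in \S\ref{chainsection}.

\subsection{Notation and Conventions}

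All rings and schemes below have characteristic $p > 0$, and $q > 1$ is a power of $p$. A variety is a geometrically integral separated scheme of finite type over a field. A $K$-variety is {\em unirational} if it receives a dominant rational map over $K$ from an affine space; the map need not be separable.

For vectors $x, y$ with three coordinates, we write $x \cdot y$ for the dot product, $x \times y$ for the cross product, and $x^q$ for the vector of $q$th powers. We use the same notation for points of $\P^2$. The degree of a line bundle on a curve over a field $k$ is always taken over $k$, even if the curve is not geometrically connected.

\section{Cyclic incidence varieties}
\label{defsection}

We first introduce the split forms of the varieties (\ref{XLeqn}). From now on, subscripts index points of $\P^2$ rather than coordinates.

\begin{definition}
For $m \geq 2$, let $X_m \subset (\P^2_{\F_p})^m$ be the scheme of tuples $(x_i)_{i \in \Z/m}$ such that
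\[
x_i^q \cdot x_{i+1} = 0 \quad \text{for all } i \in \Z/m.
\]
We let $1 \in \Z/m$ act on $X_m$ by the shift $(x_i)_i \mapsto (x_{i+1})_i$.
\end{definition}

We will also use open chains. For $n \geq 1$, let $W_n \subset (\P^2)^n$ be defined by $x_i^q \cdot x_{i+1} = 0$ for $1 \leq i < n$. Then $W_1 = \P^2$, and $W_{n+1} \rightarrow W_n$ is the projectivization of a vector bundle of rank $2$.

\begin{proposition}
\label{smooth}
The scheme $X_m$ is a smooth projective variety of dimension $m$. Its canonical bundle is the restriction of $\calO(q-2, \dots, q-2)$.
\end{proposition}

\begin{proof}
We may work over $\overline{\F}_p$. At a point of $X_m$, the differential of the $i$th equation is $x_i^q \cdot dx_{i+1}$. It involves only the factor with index $i+1$. It is nonzero, because it cuts out the tangent space to a line in that factor. The $m$ differentials are therefore independent, so $X_m$ is smooth of dimension $m$. The canonical bundle is given by adjunction.

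It remains to prove connectedness. Consider the projection $X_m \rightarrow W_{m-1}$ which forgets $x_m$. As a set, its fiber over a closed point $(x_1, \dots, x_{m-1})$ is the intersection of the two lines
\[
x_{m-1}^q \cdot y = 0, \qquad x_1^{1/q} \cdot y = 0.
\]
This is a point or a line. So the projection is proper and surjective with connected fibers, and its target is connected.
\end{proof}

We will need to twist $X_m$ over bases other than fields.

\begin{definition}
Let $T \rightarrow S$ be a $\Z/m$-torsor, and let $\tau$ be the automorphism of $T$ given by $1 \in \Z/m$. Let $X_T \subset \R_{T/S}(\P^2_T)$ be the closed subscheme whose points in an $S$-scheme $S'$ are
\[
X_T(S') = \{ x \in \P^2(T \times_S S') \mid x^q \cdot \tau(x) = 0 \},
\]
where $\tau(x)$ is the pullback of $x$ by $\tau$. When $T = \Spec(L)$ and $S = \Spec(K)$, this is the scheme $X_L$ of (\ref{XLeqn}).
\end{definition}

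The rule $x \mapsto (\tau^i(x))_i$ identifies $X_T(S')$ with the set of $\Z/m$-equivariant morphisms $T \times_S S' \rightarrow X_m$. Therefore
\begin{equation}
\label{quotient}
X_T \simeq (X_m \times T)/(\Z/m)
\end{equation}
for the diagonal action. The formation of $X_T$ commutes with base change, and $X_T \simeq X_m \times S$ if $T$ is trivial. By Proposition \ref{smooth}, $X_T \rightarrow S$ is smooth and proper, and its fibers are projective varieties of dimension $m$.

Let $\Phi \subset \P^2_{\F_p}$ be the Fermat curve $x^q \cdot x = 0$. The $\tau$-invariant solutions $x$ form a closed subscheme $\Phi \times S \subset X_T$, which we call the {\em diagonal}.

\begin{lemma}
\label{point}
The morphism $X_T \rightarrow S$ has a section.
\end{lemma}

\begin{proof}
It suffices to show that $\Phi(\F_p) \neq \emptyset$. On $\F_p^3$ the equation of $\Phi$ reads $a^2 + b^2 + c^2 = 0$. This has a nonzero solution by the Chevalley--Warning theorem.
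\end{proof}

\section{A parametrization}
\label{paramsection}

In this section we prove the positive half of Theorem \ref{criterion}. The method is to choose all but one of the points $x_i$ in succession. After a Frobenius substitution, the remaining point is the intersection of two lines.

\begin{proposition}
\label{unirational}
Let $L$ be a Galois $K$-algebra with group $\Z/m$. If $L$ is not a field, then $X_L$ is unirational over $K$.
\end{proposition}

\begin{proof}
The generator $\tau$ permutes the field factors of $L$ transitively. We may therefore write $L = M^e$ with $e \geq 2$, where $M/K$ is a cyclic field extension of degree $n = m/e$ with generator $\rho$, and
\[
\tau(a_1, \dots, a_e) = (a_2, \dots, a_e, \rho(a_1)).
\]
For a $K$-algebra $A$, the set $X_L(A)$ then consists of the tuples $(x_1, \dots, x_e) \in \P^2(M \otimes_K A)^e$ such that
\begin{equation}
\label{unfolded}
x_i^q \cdot x_{i+1} = 0 \quad (1 \leq i < e), \qquad\quad x_e^q \cdot \rho(x_1) = 0.
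\end{equation}

Let $W$ be the scheme of tuples $(u, x_2, \dots, x_{e-1})$ of points of $\P^2$ such that $(u^q, x_2, \dots, x_{e-1})$ lies in $W_{e-1}$. (If $e = 2$, then $W = \P^2$.) It is a tower of $e-2$ Zariski locally trivial $\P^1$-bundles over $\P^2$, so it is a rational variety of dimension $e$. Hence $V := \R_{M/K}(W_M)$ is a rational $K$-variety of dimension $m$. Given a point of $V$, set
\[
x_1 := u^q, \qquad x_e := x_{e-1}^q \times \rho(u).
\]
Then $x_{e-1}^q \cdot x_e = 0$, and
\[
x_e^q \cdot \rho(x_1) = (x_e \cdot \rho(u))^q = 0.
\]
So (\ref{unfolded}) holds. We obtain a $K$-morphism $\phi\colon V^{\circ} \rightarrow X_L$, where $V^{\circ} \subset V$ is the open subscheme on which the cross product defines a point of $\P^2$.

We check that $V^{\circ}$ is nonempty. A $\overline{K}$-point of $V$ is a family of $n$ points of $W(\overline{K})$, indexed by the $K$-embeddings of $M$, and $\rho$ permutes the members of the family. Take all of them equal to one point of $W(\overline{K})$ for which $x_{e-1}^q \neq u$ in $\P^2$. Such a point exists. Indeed, if $e = 2$ the condition is $u^{q^2} \neq u$, and if $e > 2$ we can move $x_{e-1}$ along a line while keeping $u$ fixed. The resulting point of $V$ lies in $V^{\circ}$.

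Finally, $\phi$ is injective on $\overline{K}$-points, because $x_1 = u^q$ determines $u$. Since $V^{\circ}$ and $X_L$ are varieties of the same dimension, $\phi$ is dominant.
\end{proof}

\section{Points over function fields}
\label{pointssection}

We now turn to the case in which $L$ is a field. Throughout this section, $k$ is a perfect field, and $C$ is a smooth projective connected curve over $k$. We identify $\P^2(k(C))$ with the set of $k$-morphisms $x \colon C \rightarrow \P^2$, and write $d(x) := \deg x^*\calO(1)$.

The argument compares two estimates for $\deg \Omega^1_C$. The first is a lower bound, which comes from the incidence relation.

\begin{lemma}
\label{wronskian}
Let $x, y \in \P^2(k(C))$ satisfy $y^q \cdot x = 0$, and suppose that $x \notin \P^2(k(C)^p)$. Then
\[
q\,d(y) - 2\,d(x) \leq \deg \Omega^1_C.
\]
\end{lemma}

\begin{proof}
Let $\calL := x^*\calO(1)$ and $\calM := y^*\calO(1)$. Locally on $C$, represent $x$ and $y$ by nowhere vanishing vectors of regular functions. Replacing $x$ by $\lambda x$, for a unit $\lambda$, multiplies $x \times dx$ by $\lambda^2$. So $x \times dx$ is a global section of $(\calL^{2} \otimes \Omega^1_C)^{\oplus 3}$.

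If this section were zero, then all ratios of coordinates of $x$ would have zero differential. As $k$ is perfect, they would be $p$th powers, contrary to hypothesis. So $x$ and $dx$ are linearly independent at the generic point of $C$.

Differentiating $y^q \cdot x = 0$ gives $y^q \cdot dx = 0$. Thus $y^q$ is orthogonal to both $x$ and $dx$, and therefore
\[
x \times dx = \theta\, y^q
\]
for a nonzero rational section $\theta$ of $\calL^{2} \otimes \calM^{-q} \otimes \Omega^1_C$. At every point of $C$, some coordinate of $y^q$ is a unit. Hence $\theta$ is regular, and this line bundle has nonnegative degree.
\end{proof}

The second estimate is an upper bound. It is a form of Castelnuovo's inequality, and it allows wild ramification.

\begin{lemma}
\label{castelnuovo}
Let $C \rightarrow B$ be a Galois cover of smooth projective connected $k$-curves, with group $G$ of order $n$. Let $x \in \P^2(k(C))$ be such that $\gamma(x) \neq x$ for all $1 \neq \gamma \in G$. Then
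\[
\deg \Omega^1_C \leq n \deg \Omega^1_B + 2(n-1)\,d(x).
\]
\end{lemma}

\begin{proof}
Let $P \in C$ be a closed point and $1 \neq \gamma \in G$. If $\gamma$ lies in the inertia group of $P$, set
\[
i_P(\gamma) := \min\{\ord_P(\gamma(a) - a) \mid a \in \calO_{C,P}\}.
\]
Otherwise set $i_P(\gamma) := 0$. The residue field extensions are separable, so the different has order $\sum_{\gamma \neq 1} i_P(\gamma)$ at $P$ \cite[Ch.\,IV, \S1, Prop.\,4]{serre}. The Hurwitz formula gives
\[
\deg \Omega^1_C = n \deg \Omega^1_B + \sum_{\gamma \neq 1} \sum_P i_P(\gamma) \deg(P).
\]
It suffices to bound each inner sum by $2d(x)$.

Fix $\gamma \neq 1$. The three coordinates of $x \times \gamma(x)$ are sections of a line bundle of degree $2d(x)$, and they are not all zero because $\gamma(x) \neq x$. Suppose that $\gamma$ lies in the inertia group of $P$, and represent $x$ by a unimodular vector over $\calO_{C,P}$. Then
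\[
x \times \gamma(x) = x \times (\gamma(x) - x),
\]
so each coordinate vanishes at $P$ to order at least $i_P(\gamma)$. Applying this to a nonzero coordinate gives the required bound.
\end{proof}

We can now show that the twists have only constant points over function fields of small genus.

\begin{theorem}
\label{constant}
Let $B$ be a smooth projective geometrically connected curve of genus $g$ over the perfect field $k$. Let $L/k(B)$ be a cyclic field extension of degree $m$ with generator $\tau$, and let $k'$ be the algebraic closure of $k$ in $L$. Assume one of the following:
\begin{itemize}
\item[(i)] $g = 0$ and $L/k(B)$ is everywhere unramified;
\item[(ii)] $q \geq 2m(g+1)$.
\end{itemize}
Then every $x \in \P^2(L)$ with $x^q \cdot \tau(x) = 0$ lies in $\P^2(k')$.
\end{theorem}

\begin{proof}
Suppose that $x \notin \P^2(k')$. Since $\bigcap_{a} L^{p^a} = k'$, we may write $x = z^{p^a}$ with $a \geq 0$ and $z \in \P^2(L) \setminus \P^2(L^p)$. The $p^a$th power of $z^q \cdot \tau(z)$ vanishes, so $z$ satisfies the same equation as $x$. We may thus assume that $x \notin \P^2(L^p)$.

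Let $L' \subset L$ be the field generated over $k(B)$ by the ratios of the coordinates of $x$. Because $L/k(B)$ is cyclic, $L'/k(B)$ is Galois, of some degree $n \leq m$, and $\tau$ preserves $L'$. By construction, no nontrivial element of $\Gal(L'/k(B))$ fixes $x$. Let $C$ be the smooth projective $k$-curve with function field $L'$, and let $d := d(x) \geq 1$ be the degree of $x$ on $C$.

The point $y := \tau^{-1}(x)$ also has degree $d$, and $y^q \cdot x = 0$. Moreover $x \notin \P^2(L'^p)$. Lemma \ref{wronskian} therefore yields
\begin{equation}
\label{lower}
(q-2)d \leq \deg \Omega^1_C.
\end{equation}
In case (i), the cover $C \rightarrow B$ is \'etale, so $\deg \Omega^1_C = -2n < 0$. This contradicts (\ref{lower}), since $q \geq 2$.

In case (ii), we combine (\ref{lower}) with Lemma \ref{castelnuovo} to get
\[
(q - 2n)d \leq n(2g-2).
\]
But $q - 2n \geq 2ng \geq 0$ and $d \geq 1$, so the left side is at least $2ng$. This is again a contradiction.
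\end{proof}

\section{Applications to unirationality}
\label{unirsection}

We first finish the proof of the criterion stated in the introduction.

\begin{theorem}$($Theorem $\ref{criterion})$
\label{criterionbody}
Let $L$ be a Galois $K$-algebra with group $\Z/m$, $m \geq 2$. Then $X_L$ is a smooth projective $K$-variety of dimension $m$ with a $K$-point. If $L$ is not a field, then $X_L$ is unirational over $K$. If $L$ is a field, then $X_L(K(s_1, \dots, s_n)) = X_L(K)$ for all $n \geq 1$.
\end{theorem}

\begin{proof}
By \S\ref{defsection} and Proposition \ref{unirational}, only the last assertion remains. The algebra $L \otimes_K K(s_1, \dots, s_{n-1})$ is a field, so by induction we may take $n = 1$. As $X_L$ is proper, we must show that every $K$-morphism $\P^1_K \rightarrow X_L$ is constant.

This may be checked over the perfect closure of $K$, over which $L$ remains a field. So assume that $K$ is perfect. The morphism is given by a point $x \in \P^2(L(s))$ with $x^q \cdot \tau(x) = 0$. The extension $L(s)/K(s)$ is everywhere unramified, and $L$ is the algebraic closure of $K$ in $L(s)$. By Theorem \ref{constant}(i), we have $x \in \P^2(L)$. In other words, $x$ comes from $X_L(K)$.
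\end{proof}

A field that is not separably closed need not have a nontrivial cyclic extension. We get around this by Weil restriction.

\begin{proof}[Proof of Theorem $\ref{main}$]
Choose a nontrivial finite Galois extension $M/K$, quadratic if possible. Choose $1 \neq \tau \in \Gal(M/K)$, and let $E \subset M$ be its fixed field. Then $M/E$ is cyclic of some degree $m \geq 2$. Let $X_M$ be the associated $E$-variety, and put
\[
X := \R_{E/K}(X_M).
\]
The extension $E/K$ is separable and is split by $M$. So $X \otimes_K M$ is the product of the base changes of $X_M$ along the $K$-embeddings $\sigma\colon E \rightarrow M$. Each algebra $M \otimes_{E, \sigma} M$ is a product of copies of $M$, because $M/K$ is Galois. Hence
\[
X \otimes_K M \simeq (X_m \otimes_{\F_p} M)^{[E:K]}.
\]
It follows that $X$ is a smooth projective variety of dimension $[M:K]$. By Proposition \ref{unirational}, it is unirational over $M$. This proves (ii) and the final assertion.

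By Theorem \ref{criterionbody}, we have $X(K) = X_M(E) \neq \emptyset$, and
\[
X(K(s_1, \dots, s_n)) = X_M(E(s_1, \dots, s_n)) = X_M(E) = X(K).
\]
So every rational map over $K$ from an affine space to $X$ is constant. This proves (i) and (iii).
\end{proof}

\begin{proof}[Proof of Theorem $\ref{both}$]
In both parts we take $X = X_L$, where $L/K$ is the quadratic extension obtained by extending the finite field of constants. By Theorem \ref{criterionbody}, $X$ is a smooth projective surface with a $K$-point, and it is unirational over $L$ but not over $K$.

For (i), write $K = k(B)$, where $k$ is finite and $B$ is a smooth projective geometrically connected curve of genus $g$. Choose $q \geq 4(g+1)$. Theorem \ref{constant}(ii) shows that $X(K)$ is contained in the finite set $\P^2(k')$, where $k'$ is the quadratic extension of $k$.

For (ii), any $q$ will do. Over a local field, the rational points of a smooth variety are Zariski dense as soon as there is one of them, by the implicit function theorem.
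\end{proof}

\section{Applications to chains of rational curves}
\label{chainsection}

In this section $k$ is algebraically closed. We prove Theorem \ref{chains} by constructing a fibration over an open subset of $\A^r$ whose moving rational curves all lie over lines parallel to the coordinate axes. We begin with a standard fact.

\begin{lemma}
\label{twopoints}
Let $V$ be a projective unirational $k$-variety, and let $v, v' \in V(k)$. Then there is a morphism $f\colon \P^1 \rightarrow V$ with $f(0) = v$ and $f(\infty) = v'$.
\end{lemma}

\begin{proof}
Choose a dominant morphism $\phi\colon N \rightarrow V$, with $N \subset \A^n$ dense and open. The closure $\Gamma \subset \P^n \times V$ of its graph surjects onto $V$. Choose a point of $\Gamma$ over $v$, and an irreducible curve in $\Gamma$ which passes through that point and meets the graph. Normalizing and completing this curve gives $\xi \in N(k(\!(s)\!))$ such that $\phi(\xi)$ specializes to $v$. By continuity, the same holds for all points $s$-adically close to $\xi$.

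In the same way we find $\xi' \in N(k(\!(1/s)\!))$ for $v'$. By weak approximation, some $\eta \in k(s)^n$ is as close as we like to both $\xi$ and $\xi'$. Take $f := \phi(\eta)$.
\end{proof}

We now describe the fibration. Fix distinct primes $\ell_1, \dots, \ell_r$, all different from $p$, and choose $q$ with $q \geq 2\ell_i\ell_j$ for all $i < j$. Let $h \in k[u]$ be a separable cubic polynomial, and let $A := \{h \neq 0\} \subset \A^1$. The equation $w^{\ell_i} = h(u)$ defines a torsor $T_i \rightarrow A$ under $G_i := \Z/\ell_i$. Its smooth completion $\overline{T}_i$ is a connected curve of positive genus.

Set $B := A^r$. For $i < j$, let $T_{ij} \rightarrow B$ be the pullback of $T_i \times T_j$ along the $i$th and $j$th projections. It is a torsor under the cyclic group $G_i \times G_j \simeq \Z/\ell_i\ell_j$. Let
\[
\pi = (\pi_1, \dots, \pi_r)\colon Y \longrightarrow B
\]
be the fiber product over $B$ of the schemes $X_{T_{ij}}$, $i < j$. The morphism $\pi$ is smooth with geometrically integral fibers, so $Y$ is a smooth variety. Let $Y' \subset Y$ be the complement of the preimages of the diagonals $\Phi \times B \subset X_{T_{ij}}$. It is a dense open subset.

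By a {\em coordinate line} we mean a curve in $B$ obtained by fixing all coordinates but one.

\begin{lemma}
\label{coordlines}
With notation as above:
\begin{itemize}
\item[(i)] For every coordinate line $\Lambda \subset B$, the scheme $\pi^{-1}(\Lambda)$ is a unirational variety.
\item[(ii)] For every $y \in Y'(k(s))$, at most one of the functions $\pi_i(y) \in k(s)$ is nonconstant.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The scheme $\pi^{-1}(\Lambda)$ is smooth over $\Lambda$ with geometrically integral fibers, so it is a variety. For each pair $i < j$, at least one of the $i$th and $j$th coordinates is constant on $\Lambda$. The corresponding torsor is trivial over $\Lambda$, so the fiber of $T_{ij}$ over $k(\Lambda)$ is not the spectrum of a field. By Proposition \ref{unirational}, the generic fiber of $\pi^{-1}(\Lambda) \rightarrow \Lambda$ is a product of unirational $k(\Lambda)$-varieties. Since $\Lambda$ is rational, (i) follows.

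(ii) Suppose that $\pi_i(y)$ and $\pi_j(y)$ are nonconstant for some $i < j$. The fiber of $T_i$ over $\pi_i(y)$ has no $k(s)$-point, because $\overline{T}_i$ has positive genus. It is a torsor under a group of prime order, so it is the spectrum of a field of degree $\ell_i$ over $k(s)$. The same holds for $j$. As the two degrees are coprime, the fiber of $T_{ij}$ over $\pi(y)$ is the spectrum of a field $L$.

The component of $y$ in $X_{T_{ij}}$ is a point $x \in \P^2(L)$ with $x^q \cdot \tau(x) = 0$. Theorem \ref{constant}(ii), with $g = 0$ and $m = \ell_i\ell_j$, gives $x \in \P^2(k)$. Then $\tau(x) = x$, so $x$ lies on the diagonal. This contradicts the definition of $Y'$.
\end{proof}

\begin{lemma}
\label{model}
The variety $Y$ is birational to a smooth projective variety.
\end{lemma}

\begin{proof}
Let $G := \prod_i G_i$. It acts on $X_{\ell_i\ell_j}$ through $G_i \times G_j$, and hence diagonally on the smooth projective $k$-variety
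\[
P := \prod_{i<j} X_{\ell_i\ell_j} \times \prod_i \overline{T}_i.
\]
The action is generically free, and by (\ref{quotient}), $Y$ is a dense open subset of $P/G$.

The group $G$ is abelian of order prime to $p$, so $[P/G]$ is a smooth tame stack with diagonalizable stabilizers. Bergh's theorem \cite[Th.\,1.2]{bergh} states that such a stack acquires a smooth coarse space after finitely many blow-ups along smooth nowhere dense centers and root constructions along smooth divisors. A root construction does not change the coarse space. A blow-up induces a projective birational morphism of coarse spaces, because a power of its relatively ample line bundle descends. So the final coarse space is smooth, projective, and birational to $P/G$.
\end{proof}

\begin{theorem}$($Theorem $\ref{chains})$
Let $Z$ be a smooth projective variety birational to $Y$, and let $U_0 \subset Z$ be a dense open subset which this birational map identifies with an open subset of $Y'$. Then for every dense open $U \subset U_0$, a general pair of points of $Z$ is joined by a $U$-chain of length $r$, but by no shorter $U$-chain.
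\end{theorem}

\begin{proof}
We regard $U$ as an open subset of both $Z$ and $Y'$. Since $\pi$ is smooth, $\pi(U)$ is a dense open subset of $B$. For $z, z' \in U(k)$, write $\pi(z) = (b_1, \dots, b_r)$ and $\pi(z') = (b'_1, \dots, b'_r)$, and put
\[
c_n := (b'_1, \dots, b'_n, b_{n+1}, \dots, b_r), \qquad 0 \leq n \leq r.
\]
Each map $(z, z') \mapsto c_n$ is dominant. So for $(z,z')$ in a dense open subset of $U \times U$, every $c_n$ lies in $\pi(U)$, and $b_i \neq b'_i$ for all $i$. Fix such a pair.

Choose points $z_n \in U(k)$ over $c_n$, with $z_0 = z$ and $z_r = z'$. For $1 \leq n \leq r$, the points $c_{n-1}$ and $c_n$ lie on a coordinate line $\Lambda_n$. By Lemma \ref{coordlines}(i), the closure of $U \cap \pi^{-1}(\Lambda_n)$ in $Z$ is a projective unirational variety. It contains $z_{n-1}$ and $z_n$, so Lemma \ref{twopoints} joins them by a morphism from $\P^1$. This gives a $U$-chain of length $r$ from $z$ to $z'$.

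Conversely, consider any $U$-chain from $z$ to $z'$. Each of its morphisms meets $U$, and so defines a point of $Y'(k(s))$. By Lemma \ref{coordlines}(ii), the images in $B$ of its two endpoints differ in at most one coordinate. Since $\pi(z)$ and $\pi(z')$ differ in all $r$ coordinates, the chain has length at least $r$.
\end{proof}

\end{document}
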